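\documentclass[leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3cm]{geometry}

\newtheorem{teo}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{remark}[lem]{Remark}
\newtheorem{assum}{Assumption}
\renewcommand{\theassum}{\Alph{assum}}
\numberwithin{equation}{section}

\newcommand{\pp}{\mathbb{P}}
\newcommand{\ee}{\mathbb{E}}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\br}[2]{\langle #1,#2\rangle}
\newcommand{\ep}{\varepsilon}

\begin{document}

\title{Equilibrium and Wealth Condensation in\\ Individual-Based Exchange Economies}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study markets in which $N$ agents meet in random pairs and replace their holdings by random linear combinations, as in the kinetic models of wealth distribution. On bounded time intervals a large market follows a kinetic equation. That equation has a continuum of self-similar solutions, and does not tell what the finite market does in the long run. We prove that the growth rate and the equilibrium wealth distribution of the finite market converge, as $N\to\infty$, to those of the slowest self-similar solution. We also establish the condensation transition predicted in the physics literature. Below an explicit threshold the kinetic approximation is valid uniformly in time. Above it a bounded number of agents own almost everything, and the growth rate falls short of its limit by an explicit multiple of $(\log N)^{-2}$. No conservation law or exact solvability is assumed.
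\end{abstract}

\section{Introduction}

This paper is about markets built as follows. There are $N$ agents, and agent $i$ holds an amount $X_i(t)>0$ of a single asset. Agents meet in pairs chosen uniformly at random. At each meeting the two holdings are multiplied by an independent random $2\times2$ matrix with nonnegative entries. The matrix describes both trade and risky returns, and need not conserve the total.

These systems belong to the class for which Remenik (2009) proved a law of large numbers and a central limit theorem. In particular, on a fixed time interval the empirical measure
\[\nu^N_t=\frac1N\sum_{i=1}^N\delta_{X_i(t)}\]
converges to the solution of a kinetic equation. Applications mostly use the steady states of this equation, which amounts to letting $t\to\infty$ in a market of fixed size. A theorem on bounded intervals says nothing about that regime. The gap matters here, because the equation has infinitely many self-similar solutions, with different growth rates and different tails. Our goal is to determine the long-run behavior of the finite market.

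Theorem \ref{thm:eq} shows that, in equilibrium, the growth rate and the rescaled wealth distribution converge to those of one explicit self-similar solution. The other results describe a phase transition. On one side, the kinetic equation predicts the distribution of wealth shares uniformly in time (Theorem \ref{thm:pareto}). On the other, the richest $k$ agents own nearly all the wealth, with $k$ independent of $N$ (Theorem \ref{thm:cond}). In this second phase we also find the leading finite-size correction to the growth rate (Theorem \ref{thm:bd}).

Linear exchange rules were proposed as an explanation of Pareto's law by Cordier, Pareschi and Toscani (2005), among others. The information percolation model of Duffie and Manso (2007) has the same form. The kinetic equation is well understood: see Matthes and Toscani (2008), Bassetti and Ladelli (2012), and Buraczewski, Kolesko and Meiners (2021). For the finite market, Cortez (2018) proved propagation of chaos uniformly in time when every exchange conserves wealth exactly. He also showed that, when wealth is conserved only in the mean, the moments of the finite system degenerate as $t\to\infty$.

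The picture we prove comes from physics. Bouchaud and M\'ezard (2000) predicted wealth condensation by analogy with the directed polymers on trees of Derrida and Spohn (1988). Cook and Derrida (1990) proposed the tree formula for the top Lyapunov exponent of a product of large sparse random matrices, which is what our growth rate is. The $(\log N)^{-2}$ correction is the one predicted for noisy fronts by Brunet and Derrida (1997).

The rigorous results we know of concern exactly solvable weights (Comets, Moreno and Ram\'irez, 2019), or systems in which particles are selected or copied instead of added. For the latter, B\'erard and Gou\'er\'e (2010) proved the Brunet--Derrida correction, and Durrett and Remenik (2011) proved selection of the minimal speed. Tough (2023) and Berestycki and Tough (2024) proved selection of the profile in two Brownian models. Jonckheere and Shneer (2026) describe the travelling waves of further systems of this type.

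The proof of Theorem \ref{thm:eq} follows the outline of Berestycki and Tough: a bound on the speed gives tightness, and one then classifies the stationary limits. Their classification uses a steepness comparison for parabolic equations, which is not available here. We replace it by a representation of all solutions of the kinetic equation that exist for all $t\in\rr$ (Proposition \ref{prop:eternal}). The key point is that the logarithm of the limit of a multiplicative martingale solves the \emph{linearized} equation almost surely. Multiplicative martingales and Choquet--Deny arguments are established tools for fixed points of the smoothing transform; see Alsmeyer, Biggins and Meiners (2012) and Alsmeyer and Mallein (2022). The link between loss of growth and localization is borrowed from polymer theory (Carmona and Hu, 2002; Bates and Chatterjee, 2020). The test functions for Theorem \ref{thm:bd} are built from Brunet and Derrida's sine profile.

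Section \ref{sec:model} sets up the model. Section \ref{sec:lln} states the law of large numbers in equilibrium, and Section \ref{sec:phase} states the results on the phase transition. The proofs are collected in Section \ref{sec:proofs}.

\section{Description of the Model}\label{sec:model}

\subsection{Introductory example}

\begin{ex}\label{ex:cpt}
In the model of Cordier, Pareschi and Toscani, two agents who meet hand each other a fraction $g\in(0,1)$ of their wealth, and each receives a random return:
\[(x,y)\longmapsto\big((1-g+\eta)x+gy,\ (1-g+\eta')y+gx\big).\]
Here $\eta,\eta'$ are independent copies of a bounded centered variable, and $1-g+\eta$ is bounded away from $0$. Wealth is conserved in the mean. Our results show that the fate of the market is decided by the sign of
\begin{equation}\label{eq:cpt}
\ee\big[(1-g+\eta)\log(1-g+\eta)\big]+g\log g .
\end{equation}
If it is negative, the kinetic equation describes the wealth shares at all times. If it is positive, a few agents end up with almost everything. Total wealth then decays exponentially, at a rate bounded away from zero in $N$, although its expectation is constant.
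\end{ex}

\subsection{Description of the General Model}

Let $(a,b,a',b')$ be a random vector with the same law as $(a',b',a,b)$. This symmetry can always be arranged by tossing a coin for the roles of the two agents. Each unordered pair $\{i,j\}$ meets at rate $1/(N-1)$, so each agent has meetings at rate $1$. At a meeting,
\[(X_i,X_j)\longmapsto(aX_i+bX_j,\ a'X_j+b'X_i),\]
with a fresh copy of the vector. Private shocks are the case $b=b'=0$. The following is assumed throughout.

\begin{assum}\label{assum:A}
There is $K>1$ such that $K^{-1}\le a\le K$ and $0\le b\le K$ almost surely, and $\pp(b>0)>0$.
\end{assum}

We fix $b_0\in(0,1]$ with $\pp(b\ge b_0)>0$. Define a measure $\rho$ on $(-\infty,\log K]$ and a function $S$ by
\[\int g\,d\rho=\ee\big[g(\log a)+g(\log b)\mathbf 1_{b>0}\big],\qquad S(z)=\int e^{zy}\rho(dy)-1\quad(\operatorname{Re}z\ge0).\]
Thus $S(s)=\ee(a^s+b^s)-1$ for $s>0$, and $S(0)>0$. The function $sS'(s)-S(s)$ is negative near $0$, and is strictly increasing unless $S$ is constant. Hence $S(s)/s$ has a unique minimizer $\alpha$ in $(0,1]$. We put
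\[\gamma=\frac{S(\alpha)}{\alpha}=\min_{0<s\le1}\frac{S(s)}s .\]
We call the market \emph{Pareto} if $S'(1)<S(1)$, \emph{critical} if $S'(1)=S(1)$, and \emph{condensed} if $S'(1)>S(1)$. In the first two phases $\alpha=1$. In the third, $\alpha<1$, $S'(\alpha)=\gamma<S(1)$ and $S''(\alpha)>0$.

The kinetic equation is, for bounded measurable $\varphi$,
\begin{equation}\label{eq:kin}
\frac d{dt}\br{\nu_t}\varphi=\iint\ee\,\varphi(ax+by)\,\nu_t(dx)\,\nu_t(dy)-\br{\nu_t}\varphi .
\end{equation}
Write $\nu_t=\Phi_t\nu_0$ for its solution. The flow $\Phi_t$ is weakly continuous, commutes with dilations, and preserves the space $\cp$ of probability measures on $(0,\infty)$. We use Theorem 1 of Remenik (2009), up to a time change by a factor tending to $1$, in the following form:
\begin{quote}
(LLN)\quad If $\nu_0^N\to\mu$ weakly on $[0,\infty)$, then $\nu^N_t\to\Phi_t\mu$ weakly in probability, uniformly for $t$ in bounded intervals.
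\end{quote}

Let $|X|=\sum_iX_i$, and let $p=X/|X|$ be the vector of \emph{shares}. Extend the meetings to all $t\in\rr$, and write $X(t)=M_{s,t}X(s)$. The matrices $M_{s,t}$ have positive diagonals, and with positive probability all entries of $M_{0,1}$ are positive. By Birkhoff's contraction argument (see Hennion, 1997), $M_{-s,0}x/|M_{-s,0}x|$ converges almost surely as $s\to\infty$ to a positive vector that does not depend on $x$. So the shares have a unique stationary law, which attracts every initial state. When they have this law we say that the market is \emph{in equilibrium}. By the ergodic theorem there is a constant $\gamma_N$, the \emph{growth rate}, such that
\[t^{-1}\log|X(t)|\longrightarrow\gamma_N\quad\text{almost surely}.\]

\section{Law of large numbers in equilibrium}\label{sec:lln}

For $\nu\in\cp$ define its \emph{scale} $\ell(\nu)$ by $\int e^{-x/\ell(\nu)}\nu(dx)=1/2$. This is a continuous substitute for the median. Let $\hat\nu$ be the dilation of $\nu$ that has scale $1$.

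\begin{assum}\label{assum:B}
There is no $h>0$ such that $\rho$ is concentrated on $h\mathbb Z$.
\end{assum}

Suppose that $\nu_t=\mathrm{Law}(e^{\gamma t}Y)$ solves \eqref{eq:kin} for all $t\in\rr$. Then Duhamel's formula gives
\begin{equation}\label{eq:fp}
Y\overset d=U^\gamma(aY_1+bY_2),
\end{equation}
where $Y_1,Y_2$ are copies of $Y$, $U$ is uniform on $(0,1)$, and $U,(a,b),Y_1,Y_2$ are independent.

We use the following result (Durrett and Liggett, 1983; in this generality, Alsmeyer, Biggins and Meiners, 2012). Let $T_1,T_2\ge0$ be random weights whose positive values do not lie in a geometric sequence $\{r^n:n\in\mathbb Z\}$. Suppose that $m(s)=\ee\sum_iT_i^s\mathbf 1_{T_i>0}$ satisfies $m(s)>1=m(\alpha)$ for $0\le s<\alpha\le1$. Then $Y\overset d=T_1Y_1+T_2Y_2$ has at most one solution in $\cp$ up to dilation. Under Assumption \ref{assum:B} this applies to \eqref{eq:fp}, for which $m(s)=(1+S(s))/(1+\gamma s)$.

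\begin{teo}\label{thm:eq}
Suppose that Assumptions \ref{assum:A} and \ref{assum:B} hold. Then $\gamma_N\to\gamma$. Equation \eqref{eq:fp} has exactly one solution $\nu_*\in\cp$ of scale $1$, and in equilibrium
\[\hat\nu^N\longrightarrow\nu_*\qquad\text{weakly in probability as }N\to\infty .\]
\end{teo}

By exchangeability, the rescaled holdings of finitely many agents become independent with law $\nu_*$. The tails of $\nu_*$ are known from the theory of \eqref{eq:fp}. In the Pareto phase the mean is finite, and the Pareto index is the root $s>1$ of $S(s)=sS(1)$ when there is one. In the other two phases the mean is infinite and the index is $\alpha$.

For each $s\in(0,\alpha)$, equation \eqref{eq:kin} also has a self-similar solution with the larger growth rate $S(s)/s$. These solutions are reached if $N\to\infty$ is taken first, from suitable heavy-tailed data. The theorem says that none of them describes the equilibrium of a large market. It rests on the following representation.

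\begin{prop}\label{prop:eternal}
Under Assumptions \ref{assum:A} and \ref{assum:B}, let $(\nu_t)_{t\in\rr}$ be a solution of \eqref{eq:kin} in $\cp$. There is a random finite measure $\Lambda$ on $(0,1]$, not almost surely zero, such that for all $t,x\in\rr$,
\[\int\exp(-e^{-x}y)\,\nu_t(dy)=\ee\exp\Big(-\int e^{S(\lambda)t-\lambda x}\Lambda(d\lambda)\Big).\]
\end{prop}

\section{The condensation transition}\label{sec:phase}

Theorem \ref{thm:eq} describes a typical agent. We now ask who owns the wealth. Let $\bar\nu$ be the dilation of $\nu$ with mean $1$, and let $\mathcal W_1$ be the Wasserstein distance. Convergence of $\bar\nu$ in $\mathcal W_1$ implies convergence of the Lorenz curve and of the Gini index. Let $p_{(1)}\ge p_{(2)}\ge\cdots$ be the ranked shares.

In the Pareto phase \eqref{eq:fp} has a solution of mean $1$, given by a martingale limit (see Section \ref{sec:prelim}). We denote it by $\bar\nu_*$.

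\begin{teo}\label{thm:pareto}
Suppose that Assumption \ref{assum:A} holds and $S'(1)<S(1)$.
\begin{enumerate}
\item[(i)] Let the initial data be deterministic, with $\nu_0^N\to\nu_0\in\cp$ and $\sup_N\br{\nu^N_0}{x^q}<\infty$ for some $q>1$. Then
\[\lim_{N\to\infty}\ \sup_{t\ge0}\ \ee\,\mathcal W_1(\bar\nu^N_t,\bar\nu_t)=0 .\]
\item[(ii)] In equilibrium, $\ee\,\mathcal W_1(\bar\nu^N,\bar\nu_*)\to0$. Moreover, $\ee p_{(1)}$ and $\gamma-\gamma_N$ are $O(N^{-c})$ for some $c>0$.
\end{enumerate}
\end{teo}

\begin{teo}\label{thm:cond}
Suppose that Assumption \ref{assum:A} holds and the market is in equilibrium.
\begin{enumerate}
\item[(i)] If $S'(1)>S(1)$, then $\displaystyle\lim_{k\to\infty}\limsup_{N\to\infty}\ee\sum_{i>k}p_{(i)}=0$.
\item[(ii)] If $S'(1)=S(1)$ and Assumption \ref{assum:B} holds, then $\ee p_{(1)}\to0$.
\end{enumerate}
\end{teo}

\begin{teo}\label{thm:bd}
If Assumption \ref{assum:A} holds and $S'(1)>S(1)$, then
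\[\gamma_N=\gamma-\frac{\pi^2\alpha S''(\alpha)}{2(\log N)^2}\,(1+o(1)).\]
\end{teo}

\begin{ex}[Continuation of Example \ref{ex:cpt}]
Here $S(1)=0$, and $S'(1)$ equals \eqref{eq:cpt}. For $\eta=\pm1/2$ with equal probabilities, the market is Pareto at $g=0.05$ and condensed at $g=0.02$.
\end{ex}

\begin{ex}
In information percolation both agents leave with the sum of their types, so $a=b=1$ and $S\equiv1$. This is the Pareto phase, and $\bar\nu_*$ is the standard exponential law. For positive initial types with a moment of order above $1$, Theorem \ref{thm:pareto} extends the law of large numbers for the normalized types to all times.
\end{ex}

\begin{remark}
In the condensed phase we do not identify the limiting law of the largest shares. We also do not prove uniformity in time outside the Pareto phase.
\end{remark}

\section{Proofs of the Results}\label{sec:proofs}

The positive constants $C,c$ do not depend on $N$. A subscript indicates dependence on a time horizon.

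\subsection{Preliminary computations}\label{sec:prelim}

The generator $\Omega_N$ acts on additive functions by
\begin{equation}\label{eq:gen}
\Omega_N\sum_ig(X_i)=\frac1{N-1}\sum_{i\ne j}\ee\,g(aX_i+bX_j)-\sum_ig(X_i).
\end{equation}
Hence $e^{-S(1)t}|X(t)|$ is a martingale, and $\Omega_N\sum X_i^2\le C\sum X_i^2$. The squared jumps of $|X|$ accumulate at rate at most $C\sum X_i^2$. So for deterministic $X(0)\in[0,\infty)^N$ and $t\le T$,
\begin{equation}\label{eq:var}
\ee|X(t)|=e^{S(1)t}|X(0)|,\qquad\operatorname{Var}|X(t)|\le C_T\sum_iX_i(0)^2 .
\end{equation}

Call $f:(0,\infty)^N\to\rr$ a \emph{level} if it is nondecreasing in each coordinate and $f(cX)=f(X)+\log c$ for all $c>0$.

\begin{lem}\label{lem:level}
In equilibrium, every level $f$ satisfies
\[\ee[f(X(t))-f(X(0))]=\gamma_Nt,\qquad \ee\,\Omega_Nf(X(0))=\gamma_N.\]
Moreover, $-\log K\le\gamma_N\le\gamma$.
\end{lem}

\begin{proof}
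For $f_0=\log|X|$ the jumps are bounded, and the first identity follows from the ergodic theorem. For general $f$, let $\xi_t=(f-f_0)(X(t))$. It depends only on the shares, so $\xi_0$ and $\xi_t$ have the same law. A meeting lowers $f$ by at most $\log K$, so $(\xi_t-\xi_0)^-$ is integrable. Truncate $\xi_0$ and $\xi_t$ at $\pm R$ and let $R\to\infty$. Monotone convergence gives $\ee(\xi_t-\xi_0)^+=\ee(\xi_t-\xi_0)^-$, which proves the first identity. The second follows by compensating the positive and negative jumps separately.

The lower bound on $\gamma_N$ follows by taking $f=N^{-1}\sum\log X_i$. Since $x^\alpha$ is subadditive, \eqref{eq:gen} gives $\Omega_N\sum X_i^\alpha\le S(\alpha)\sum X_i^\alpha$. Jensen's inequality, applied with $f=\alpha^{-1}\log\sum X_i^\alpha$, gives $\gamma_N\le\gamma$.
\end{proof}

For $f_0=\log|X|$ the lemma reads
\[S(1)-\gamma_N=\frac1{N-1}\sum_{i<j}\ee\big[d_{ij}-\log(1+d_{ij})\big],\qquad d_{ij}=(a+b'-1)p_i+(a'+b-1)p_j .\]
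Since $1+d_{ij}\in[1/K,2K]$, the bracket is comparable to $d_{ij}^2$. Expanding the square,
\begin{equation}\label{eq:overlap}
c\,\ee(a+b'-1)^2\;\ee\sum_ip_i^2-\frac CN\ \le\ S(1)-\gamma_N\ \le\ C\,\ee\sum_ip_i^2 .
\end{equation}

We use two branching random walks started from one particle at $0$. In the \emph{row walk}, each particle is replaced at rate $1$ by two children displaced by $\log a$ and $\log b$, the second being absent if $b=0$. The \emph{column walk} uses $(a,b')$ in place of $(a,b)$. Both have displacement intensity $\rho$, and neither can die out. Write $V_w$ for the position of particle $w$, and $\mathcal N_t$ for the population at time $t$. Conditioning on the first branching shows that, for the row walk,
\begin{equation}\label{eq:wild}
\Phi_t\mu=\mathrm{Law}\Big(\sum_{w\in\mathcal N_t}e^{V_w}Y_w\Big),\qquad Y_w\text{ i.i.d. with law }\mu .
\end{equation}

The following facts hold for both walks, along integer times (Biggins, 1976, 1977, 1992).
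\begin{itemize}
\item Almost surely $t^{-1}\max_wV_w\to\inf_{s>0}S(s)/s$. In the condensed phase this limit is $\gamma$.
\item If $S(q)<qS(1)$ for some $q\in(1,2]$, the martingale $e^{-S(1)t}\sum_we^{V_w}$ converges almost surely and in $L^q$ to a positive limit of mean $1$.
\end{itemize}
In the Pareto phase the condition in the second fact holds for all $q>1$ close to $1$. The law of the limit for the row walk is $\bar\nu_*$. By the branching property, $\Phi_t\bar\nu_*$ is the dilation of $\bar\nu_*$ by $e^{S(1)t}$.

Let $W_T=\sum_{w\in\mathcal N_T}e^{V_w}$ for the column walk. Let $W^N_T=|M_{0,T}e_1|$ be the total wealth produced by one unit given to agent $1$.

\begin{lem}\label{lem:column}
Fix $T$. For every probability vector $p$ and convex $F$, we have $\ee F(|M_{0,T}p|)\le\ee F(W^N_T)$. For $r>0$,
\[\lim_N\ee (W_T^N)^{-r}=\ee W_T^{-r},\qquad\liminf_N\ee\log W^N_T\ge\ee\log W_T.\]
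In the Pareto and condensed phases, $\liminf_{T\to\infty}T^{-1}\ee\log W_T\ge\gamma$ along the integers.
\end{lem}

\begin{proof}
The first claim holds because $|M_{0,T}p|=\sum_kp_k|M_{0,T}e_k|$, and the $|M_{0,T}e_k|$ are identically distributed. The number of agents reached by the initial unit is dominated by a Yule process. So with probability tending to $1$ no two of them meet each other before time $T$, and $W^N_T\to W_T$ in law. Both variables are at least $K^{-n}$, where $n$ is Poisson with mean $T$. This gives the uniform integrability needed for the two limits in $N$. The same bound, Fatou's lemma and the two facts above give the last claim.
\end{proof}

\subsection{Proof of Proposition \ref{prop:eternal} and Theorem \ref{thm:eq}}

\begin{proof}[Proof of Proposition \ref{prop:eternal}]
Put $u(t,x)=1-\int\exp(-e^{-x}y)\,\nu_t(dy)\in(0,1)$, and $u(t,+\infty)=0$. Then \eqref{eq:kin} becomes
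\begin{equation}\label{eq:kpp}
\partial_tu=\rho*u-u-R,\qquad R(t,x)=\ee\big[u(t,x-\log a)\,u(t,x-\log b)\big],
\end{equation}
with convolution in $x$. The function $u$ is concave and increasing in $e^{-x}$. So $u$ is nonincreasing in $x$, and $e^xu$ is nondecreasing. With Assumption \ref{assum:A} this gives
\begin{equation}\label{eq:harnack}
cu^2\le R\le Cu^2,\qquad|\partial_t\log u|+|\partial_x\log u|\le C .
\end{equation}

\emph{Step 1.} For the row walk and $r\ge0$, define
\[P_r(t,x)=\prod_{w\in\mathcal N_r}\big(1-u(t-r,x-V_w)\big),\qquad Z_r(t,x)=\sum_{w\in\mathcal N_r}u(t-r,x-V_w).\]
By \eqref{eq:kpp}, $P_r(t,x)$ is a bounded martingale in $r$. Call its limit $P_\infty(t,x)$. By \eqref{eq:harnack}, $\log Z_r$ is Lipschitz in $(t,x)$, uniformly in $r$. Hence the event $\{\sup_rZ_r(t,x)<\infty\}$ does not depend on $(t,x)$. Since $P_r\le e^{-Z_r}$, this event contains $\{P_\infty(0,x)>0\}$, whose probability is at least $1-u(0,x)$. Letting $x\to\infty$ shows that $\sup_rZ_r(t,x)<\infty$ almost surely.

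\emph{Step 2.} Again by \eqref{eq:kpp}, $Z_r(t,x)$ is a submartingale in $r$ with drift $\sum_wR(t-r,x-V_w)$. If it is stopped when it first exceeds a constant, it is bounded. The stopped process therefore converges, and its total drift has finite mean. Step 1 and \eqref{eq:harnack} now show that, almost surely, $Z_r(t,x)$ converges and
\[\int_0^\infty\sum_{w\in\mathcal N_r}u(t-r,x-V_w)^2\,dr<\infty .\]
By the Lipschitz bound, almost surely $Z_r$ converges locally uniformly to a continuous function $Z\ge0$. The same bound gives a random sequence $r_n\to\infty$ along which $\sum_wu(t-r_n,x-V_w)^2\to0$ locally uniformly in $(t,x)$. Along this sequence $\log P_r+Z_r\to0$. Thus
\begin{equation}\label{eq:uZ}
1-u(t,x)=\ee e^{-Z(t,x)} .
\end{equation}

\emph{Step 3.} Sum \eqref{eq:kpp} over the particles of $\mathcal N_{r_n}$, and integrate over a bounded interval of $t$. The contribution of $R$ tends to $0$ by Step 2. Dominated convergence applies to the convolution, because $Z_r(t,x-y)\le KZ_r(t,x)$ for $y\le\log K$. So almost surely
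\[\partial_tZ=\rho*Z-Z\quad\text{on }\rr^2 .\]
Also $Z$ is nonincreasing in $x$, and $e^xZ$ is nondecreasing.

Convolution with $\rho$ is a bounded operator for the norm $\sup_x|g(x)|/(1+e^{-x})$. Hence $Z(t,\cdot)=\sigma_s*Z(t-s,\cdot)$ for $s\ge0$, where $\sigma_s=e^{-s}\sum_ns^n\rho^{*n}/n!$. It follows that $Z=\sigma*Z$ on $\rr^2$, with $\sigma(ds,dy)=\mathbf 1_{[0,1]}(s)\,ds\,\sigma_s(dy)$. By Assumption \ref{assum:B}, the support of $\sigma$ generates a dense subgroup of $\rr^2$.

For such a measure, the theorem of Deny (1960) states that every continuous nonnegative solution of $Z=\sigma*Z$ is a mixture of real exponentials that solve the same equation. These exponentials are $e^{S(\lambda)t-\lambda x}$. So $Z(t,x)=\int e^{S(\lambda)t-\lambda x}\Lambda(d\lambda)$ for a finite measure $\Lambda$, which is determined by $Z(0,\cdot)$.

The two monotonicity properties confine $\Lambda$ to $[0,1]$. Letting $x\to\infty$ in \eqref{eq:uZ} shows that $\Lambda(\{0\})=0$ almost surely. Finally $\pp(\Lambda\ne0)>0$, because $u>0$.
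\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eq}]
\emph{Step 1: tightness.} For $\nu\in\cp$ let
\[D(\nu)=\iint\ee\log(a+by/x)\,\nu(dx)\nu(dy),\qquad\Delta(\nu)=\iint|\log x-\log y|\,\nu(dx)\nu(dy).\]
The function $D$ is invariant under dilations, lower semicontinuous and bounded below. Using the event $\{b\ge b_0\}$ we get $D\ge c\Delta-C$. Lemma \ref{lem:level} with $f=N^{-1}\sum\log X_i$ gives $\ee D(\nu^N)=\gamma_N+O(1/N)$ in equilibrium. So $\ee\Delta(\nu^N)$ is bounded.

If $\Delta(\nu)\le M$, the logarithm of a sample from $\nu$ is within $M$ in mean of some constant. That constant is within $C(1+M)$ of $\log\ell(\nu)$. Hence the laws of $\hat\nu^N$ are tight. Take any subsequence along which they converge to a law $\mathfrak m$ and $\gamma_N\to\gamma_\infty$. Then
\begin{equation}\label{eq:Dm}
\int D\,d\mathfrak m\le\gamma_\infty\le\gamma .
\end{equation}

\emph{Step 2: invariance.} Apply (LLN) conditionally on the initial state. By stationarity, $\mathfrak m$ is invariant under the semiflow $\mu\mapsto\widehat{\Phi_t\mu}$. Taking a two-sided stationary extension, we see that $\mathfrak m$-almost every $\mu$ has a backward orbit under this semiflow. After undoing the dilations, $\mu=\nu_0$ for a solution $(\nu_t)_{t\in\rr}$ of \eqref{eq:kin} in $\cp$.

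For almost every $\mu$ we have $\Delta(\mu)<\infty$, so $\log x$ is $\mu$-integrable. The nonlinear Markov process associated with \eqref{eq:kin} has logarithmic jumps bounded below, so compensation gives
\[\br{\nu_t}{\log}=\br\mu\log+\int_0^tD(\nu_s)\,ds.\]
By the ergodic theorem, $t^{-1}\br{\nu_t}\log$ converges almost surely to a finite limit $V(\mu)$, with $\int V\,d\mathfrak m=\int D\,d\mathfrak m$. In particular $\liminf_{t\to\infty}\Delta(\nu_t)<\infty$.

\emph{Step 3: the speed.} Fix such a $\mu$, and let $u$ and $\Lambda$ be as in Proposition \ref{prop:eternal} and its proof. Suppose that $v$ is such that, with positive probability, $\Lambda$ charges $\{\lambda:S(\lambda)>\lambda v\}$. On that event $Z(t,vt)\to\infty$. So there is $\ep>0$ with $u(t,vt)\ge2\ep$ for large $t$. This implies $\nu_t([\ep e^{vt},\infty))\ge\ep$, and therefore
\[\ep\big(vt+\log\ep-\br{\nu_t}\log\big)\le\Delta(\nu_t).\]
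Letting $t\to\infty$ along times at which $\Delta(\nu_t)$ is bounded gives $V(\mu)\ge v$.

Every $v<\gamma$ has the property just used, so $V(\mu)\ge\gamma$. Unless $\Lambda$ is almost surely carried by $\{\alpha\}$, some $v>\gamma$ has it too, and then $V(\mu)>\gamma$.

\emph{Step 4: conclusion.} Comparing with \eqref{eq:Dm}, we get $\gamma_\infty=\gamma$ and $V=\gamma$ almost surely. So for $\mathfrak m$-almost every $\mu$, the measure $\Lambda$ is carried by $\{\alpha\}$. Then $u(t,x)=u(0,x-\gamma t)$, and $\mu$ solves \eqref{eq:fp}. It has scale $1$, so the uniqueness result quoted in Section \ref{sec:lln} gives $\mathfrak m=\delta_{\nu_*}$. The subsequence was arbitrary.
\end{proof}

\subsection{Proof of Theorems \ref{thm:pareto} and \ref{thm:cond}}

\begin{proof}[Proof of Theorem \ref{thm:pareto}]
Decreasing $q$ if necessary, assume $q\in(1,2]$ and $S(q)<qS(1)$.

\emph{Step 1: moments of the shares.} Let $m_s(t)=\br{\nu^N_t}{x^s}$ and $G_t=m_q(t)/m_1(t)^q=\br{\bar\nu^N_t}{x^q}$. We have $(x+y)^q\le x^q+y^q+qx^{q-1}y$ and $m_{q-1}\le m_1^{q-1}$. So \eqref{eq:gen} gives $\Omega_Nm_q\le S(q)m_q+Cm_1^q$. Normalize so that $m_1(0)=1$. By \eqref{eq:var},
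\[\ee m_q(T)\le e^{S(q)T}G_0+C_T.\]
For $r\in(0,1)$, H\"older's inequality and Lemma \ref{lem:column} give
\begin{equation}\label{eq:holder}
\ee G_T^r\le\big(e^{rS(q)T}G_0^r+C_T^r\big)\Big(\ee(W^N_T)^{-qr/(1-r)}\Big)^{1-r}.
\end{equation}

Since $\gamma=S(1)$, Lemma \ref{lem:column} provides $T$ with $q\,\ee\log W_T>S(q)T$. As $N\to\infty$, the coefficient of $G_0^r$ in \eqref{eq:holder} converges to a number whose logarithm is
\[r\big(S(q)T-q\,\ee\log W_T\big)+o(r)\qquad(r\to0).\]
Fix $r$ so small that this is negative. Then $\ee G_T^r\le\varrho G_0^r+C$ for large $N$, with $\varrho<1$. Inequality \eqref{eq:holder} also controls the times in $[0,T]$. So $\sup_t\ee G_t^r$ is bounded uniformly in large $N$ for the data of (i). The same holds in equilibrium, since $G\le N^{q-1}$ is integrable there.

Now $\sum p_i^2\le\sum p_i^q\le(N^{1-q}G)^r$, because $\sum p_i^q\le1$. This, \eqref{eq:overlap} and $\gamma_N\le\gamma$ give the last sentence of (ii).

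\emph{Step 2: contraction.} Let $\mathcal K_M$ be the set of probability measures on $[0,\infty)$ with mean $1$ and $q$-th moment at most $M$. It is compact for $\mathcal W_1$. We use the standard distance
\[d(\mu,\mu')=\sup_{\xi>0}\xi^{-q}\Big|\int e^{-\xi x}(\mu-\mu')(dx)\Big|.\]
Since $|e^{-y}-1+y|\le y^q$, the distance to $\bar\nu_*$ is bounded on $\mathcal K_M$. By \eqref{eq:wild},
\[d(\overline{\Phi_t\mu},\bar\nu_*)\le e^{(S(q)-qS(1))t}\,d(\mu,\bar\nu_*).\]
For measures of mean $1$, weak convergence to a limit of mean $1$ implies convergence in $\mathcal W_1$. So $\overline{\Phi_t\mu}\to\bar\nu_*$ in $\mathcal W_1$, uniformly in $\mu\in\mathcal K_M$.

\emph{Step 3: conclusion.} Suppose $\bar\nu^N_0\in\mathcal K_M$. Then $\sum p_i^2\to0$, so by \eqref{eq:var} $m_1(t)/m_1(0)$ concentrates at $e^{S(1)t}$. With (LLN) and the compactness of $\mathcal K_M$, we obtain for each $T$
\[\sup_{t\le T}\ee\,\mathcal W_1\big(\bar\nu^N_t,\overline{\Phi_t\nu_0^N}\big)\to0,\]
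uniformly over such initial data. This proves (i) on $[0,T]$.

For $t\ge T$, Step 1 shows that $\bar\nu^N_{t-T}\in\mathcal K_M$ outside an event of probability at most $CM^{-r}$. Apply the Markov property at time $t-T$, and then Step 2. Since $\mathcal W_1\le2$ between measures of mean $1$, letting $N$, $T$ and $M$ tend to infinity in this order gives
\[\lim_{T\to\infty}\limsup_{N\to\infty}\ \sup_{t\ge T}\ee\,\mathcal W_1(\bar\nu^N_t,\bar\nu_*)=0.\]
This holds both for the data of (i) and in equilibrium. As $\bar\nu_t\to\bar\nu_*$ by Step 2, both parts follow.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cond}]
(i) Let $\beta=S(1)-\gamma>0$, and fix $\ep,\eta\in(0,1)$. For a probability vector $p$, put $J(p)=\ee\log|M_{0,T}p|$. By Lemma \ref{lem:column} we can fix $T$ so that $\log(2/\eta)+1\le\beta T/2$ and, for large $N$,
\[J(p)\ge(\gamma-\ep)T\qquad\text{for all }p.\]

Let $p'$ be obtained from $p$ by setting to zero the coordinates larger than $\delta$. If $|p'|\ge\eta$, then \eqref{eq:var} and Chebyshev's inequality give
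\[\pp\big(|M_{0,T}p'|<\tfrac12\eta e^{S(1)T}\big)\le C_T\delta/\eta .\]
The negative part of $\log|M_{0,T}p|$ is bounded in $L^2$, by Lemma \ref{lem:column} and the Poisson bound in its proof. So for $\delta$ small enough, independently of $N$,
\[J(p)\ge S(1)T+\log(\eta/2)-1\ge(\gamma+\beta/2)T\qquad\text{whenever }|p'|\ge\eta .\]

In equilibrium, $\ee J(p)=\gamma_NT\le\gamma T$ by Lemma \ref{lem:level}. The two lower bounds on $J$ therefore give $\pp(|p'|\ge\eta)\le2\ep/\beta$. At most $1/\delta$ shares exceed $\delta$. Hence $\ee\sum_{i>1/\delta}p_{(i)}\le\eta+2\ep/\beta$ for large $N$.

(ii) If $a+b'=1$ almost surely, then $S(1)=0>S'(1)$. So in the critical phase $\ee(a+b'-1)^2>0$. Theorem \ref{thm:eq} gives $\gamma_N\to S(1)$, and \eqref{eq:overlap} gives $\ee\sum p_i^2\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bd}}

Write $L=\log N$, $T=L^4$, $k=\log K$ and $\kappa_*=S''(\alpha)/(2\alpha)$. Let
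\[Hg(x)=\int g(x+y)\,\rho(dy).\]
Fix $\kappa>0$. For small $\theta>0$, to be chosen of order $1/L$, put $v=\gamma-\kappa\theta^2$. We study
\[F_t=\sum_ig(x_i),\qquad x_i=\log X_i(t)-vt,\]
for two choices of $g$. Constants may depend on $\kappa$ and on the parameter $\ep$ below.

\paragraph{Step 1: the sine profile.}
Uniformly for $s$ near $\alpha$, we have $\theta^{-1}\operatorname{Im}S(s+i\theta)=S'(s)+O(\theta^2)$. Also $S'(\alpha)=\gamma$ and $S''(\alpha)>0$. By the intermediate value theorem there is $\alpha_\theta=\alpha+O(\theta^2)$ such that $\psi=S(z)-vz$ is real at $z=\alpha_\theta+i\theta$. Expanding its real part, we find that $h(x)=e^{\alpha_\theta x}\sin\theta x$ satisfies
\begin{equation}\label{eq:sine}
Hh-h-vh'=\psi h,\qquad\psi=\alpha(\kappa-\kappa_*)\theta^2+O(\theta^4).
\end{equation}

\paragraph{Step 2: the upper bound on $\gamma_N$.}
Take $\kappa<\kappa_*$, so that $\psi<0$. Take $\ep>0$ and $\theta=\pi\alpha/((1+3\ep)L)$. Fix $\eta>0$ so small that $x_-=\eta/\theta$ and $x_+=(\pi-\eta)/\theta$ satisfy $\alpha(x_+-x_-)\ge(1+2\ep)L$.

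Since $0<\alpha<1$, for large $N$ we have $0<h'<h$ and $h''<h'$ on $[x_-,x_+]$. Define
\[g(x)=\begin{cases}h(x_-)+h'(x_-)(e^{x-x_-}-1),&x<x_-,\\ h(x),&x_-\le x\le x_+,\\ h(x_+),&x>x_+.\end{cases}\]
As a function of $e^x$, $g$ is nonnegative, nondecreasing and concave, and hence subadditive. By \eqref{eq:gen}, the drift of $F$ is at most $\sum_i(Hg-g-vg')(x_i)$.

On $(-\infty,x_-]$ the functions $g$, $g'$ and $|h|$ are at most $e^{\alpha_\theta x_-}$. Together with \eqref{eq:sine}, this gives
\[Hg-g-vg'\le Ce^{\alpha_\theta x_-}\qquad\text{on }(-\infty,x_+-k].\]
Start with all $x_i=x_-$, and let $\tau$ be the first time at which some $x_i\ge x_+-k$. Then $\ee F_{T\wedge\tau}\le CNTe^{\alpha_\theta x_-}$, while $F_\tau\ge ce^{\alpha_\theta x_+}$. Hence $\pp(\tau\le T)\le CTN^{-\ep}$.

Let $\mathbf 1$ be the vector of ones. We have shown that $\log\max_i(M_{0,T}\mathbf 1)_i\le vT+CL$ outside an event of probability at most $CTN^{-\ep}$. By \eqref{eq:var} and Markov's inequality, the positive part of this variable has $L^2$ norm at most $CT$. So its mean is at most $vT+CL$. Lemma \ref{lem:level} with $f=\log\max_iX_i$, and monotonicity in the initial state, give
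\[\gamma_NT\le\ee\log\max_i(M_{0,T}\mathbf 1)_i\le vT+CL .\]
Letting $N\to\infty$, and then $\kappa\uparrow\kappa_*$ and $\ep\downarrow0$, we get $\liminf L^2(\gamma-\gamma_N)\ge\pi^2\alpha^2\kappa_*$.

\paragraph{Step 3: the spread in equilibrium.}
Let $y_1\ge y_2\ge\cdots$ be the ranked values of $\log X_i$. For $2n\le3N/4$, consider the level $f=(2n)^{-1}\sum_{i\le2n}y_i$. The losses of the top $2n$ agents contribute at least $-k$ to $\Omega_Nf$.

At rate at least $cn$, an agent outside the top $2n$ meets one of the top $n$ and receives at least $b_0$ times that agent's wealth. It can then take the place of the agent ranked $2n$. This adds at least $(y_n-y_{2n}+\log b_0)^+/(2n)$ to $f$. So $\Omega_Nf\ge c(y_n-y_{2n})-C$, and Lemma \ref{lem:level} gives $\ee(y_n-y_{2n})\le C$. Summing over powers of $2$,
\begin{equation}\label{eq:spread}
\ee\big(y_1-y_{\lceil N/4\rceil}\big)\le CL .
\end{equation}

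\paragraph{Step 4: a monotone subsolution.}
Now take $\kappa>\kappa_*$, so that $\psi\ge c\theta^2$. Take $\ep\in(0,1/10)$ and $\theta=\pi\alpha/((1-3\ep)L)$. Let $\bar x$ maximize $h$ on $[0,\pi/\theta]$. For large $N$,
\[h(\bar x)\le N^{1-2\ep},\qquad h\le N^{-1/2}\ \text{ on }(-\infty,0].\]

Fix $\lambda\ge1$ such that
\begin{equation}\label{eq:lambda}
\tfrac14(S(\lambda)+1)-1-v\lambda\ge0\qquad\text{for all $v$ near }\gamma .
\end{equation}
If $\rho$ charges $(0,\infty)$, this is possible because $S$ grows exponentially. Otherwise $\gamma=S'(\alpha)<0$, and again every large $\lambda$ works.

Put $x_0=ke^{-\lambda k}/2$ and $E(x)=h(x_0)e^{\lambda(x-x_0)}$. The function $\log(h/E)$ is concave on $(0,\pi/\theta)$ and vanishes at $x_0$. For small $\theta$ it is increasing on $(0,x_0]$, because $\lambda x_0<1/2$. It is nonnegative at $x_0+k$, because $h(x_0+k)/h(x_0)\ge k/(2x_0)=e^{\lambda k}$. So $h\le E$ on $(0,x_0]$, and $h\ge E$ on $[x_0,x_0+k]$. Define
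\[g(x)=\begin{cases}E(x),&x<x_0,\\ h(x),&x_0\le x\le\bar x,\\ h(\bar x),&x>\bar x.\end{cases}\]
This function is nondecreasing, and $\log g$ is Lipschitz uniformly in $N$. In particular $Hg\le Cg$. Also $g\ge c\theta$ on $[x_0,\infty)$.

Since $g\ge E$ on $(-\infty,x_0+k]$, \eqref{eq:lambda} gives
\begin{equation}\label{eq:low}
\tfrac14Hg-g-vg'\ge0\qquad\text{on }(-\infty,x_0).
\end{equation}
Since $g\ge h-N^{-1/2}$ on $(-\infty,\bar x+k]$, \eqref{eq:sine} gives
\[Hg-g-vg'\ge\psi g-2N^{-1/2}\ge\psi g/2\qquad\text{on }[x_0,\bar x].\]
The bound $Hg-g-vg'\ge\psi g/2$ extends to $x>\bar x$, because $Hg$ is nondecreasing and $g'(\bar x)=0$. Using $Hg\le Cg$, we conclude that
\begin{equation}\label{eq:high}
(1-c\theta^2)Hg-g-vg'\ge0\qquad\text{on }[x_0,\infty).
\end{equation}
The corner at $x_0$ causes no difficulty: if $v\ne0$ the agents spend zero time there, and if $v=0$ the derivative does not appear.

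\paragraph{Step 5: the lower bound on $\gamma_N$.}
Call agent $i$ \emph{high} if $x_i\ge x_0$, and \emph{low} otherwise. Let $w_{ij}=1/2$ if $i$ and $j$ are of the same kind. Otherwise let $w_{ij}=1$ if $i$ is high and $w_{ij}=0$ if $i$ is low. Then $w_{ij}+w_{ji}=1$. By monotonicity, after a meeting of $i$ and $j$ the new value of $g(x_i)$ is at least
\[w_{ij}\,g(x_i+\log a)+w_{ji}\,g(x_j+\log b),\]
with $g(-\infty)=0$. So the drift of $F$ is at least
\[\sum_i\big(\bar w_iHg-g-vg'\big)(x_i),\qquad\bar w_i=\frac1{N-1}\sum_{j\ne i}w_{ij}.\]

Put $F_*=N^{1-\ep}$. When $F\le F_*$, the proportion of high agents is at most $CN^{-\ep}/\theta=o(\theta^2)$. Then $\bar w_i\ge1/4$ for low agents, and $\bar w_i\ge1-o(\theta^2)$ for high agents. By \eqref{eq:low} and \eqref{eq:high}, the drift of $F$ is nonnegative whenever $F\le F_*$.

A meeting of $i$ and $j$ changes $F$ by at most $C(g(x_i)+g(x_j))\le CN^{1-2\ep}$. So the squared jumps of $F$ accumulate at rate at most $CN^{1-2\ep}F$. Apply the generator to $((F_*-F)^+)^2$. The first order term is nonpositive, and the second order term vanishes when $F>2F_*$. If $F_0\ge F_*$, it follows that
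\[\ee\big((F_*-F_T)^+\big)^2\le CTN^{1-2\ep}F_*,\qquad\text{so}\qquad\pp(F_T\le F_*/2)\le CTN^{-\ep}.\]

Take the market in equilibrium, dilated so that $y_{\lceil N/4\rceil}(0)=\pi/(2\theta)$. Then $F_0\ge N/4\ge F_*$. If $F_T>F_*/2$, some agent has $g(x_i)\ge N^{-\ep}/2$, and hence $x_i\ge-CL$. So
\[y_1(T)-y_{\lceil N/4\rceil}(0)\ge vT-CL\]
outside an event of probability at most $CTN^{-\ep}$. The left side is always at least $-kn$, where $n$ is the number of meetings of the initially richest agent, a Poisson variable with mean $T$. Its expectation is therefore at least $vT-CL$. By \eqref{eq:spread} and Lemma \ref{lem:level},
\[\gamma_NT=\ee\big[y_1(T)-y_1(0)\big]\ge vT-CL .\]
Letting $N\to\infty$, and then $\kappa\downarrow\kappa_*$ and $\ep\downarrow0$, we get $\limsup L^2(\gamma-\gamma_N)\le\pi^2\alpha^2\kappa_*$. Since $\alpha^2\kappa_*=\alpha S''(\alpha)/2$, this and Step 2 prove the theorem.\qed

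\section*{References}
{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Alsmeyer, G., Biggins, J. D., and Meiners, M. (2012). The functional equation of the smoothing transform. \emph{Ann. Probab.} 40.

Alsmeyer, G. and Mallein, B. (2022). A simple method to find all solutions to the functional equation of the smoothing transform. \emph{J. Theoret. Probab.} 35.

Bassetti, F. and Ladelli, L. (2012). Self-similar solutions in one-dimensional kinetic models: a probabilistic view. \emph{Ann. Appl. Probab.} 22.

Bates, E. and Chatterjee, S. (2020). The endpoint distribution of directed polymers. \emph{Ann. Probab.} 48.

B\'erard, J. and Gou\'er\'e, J.-B. (2010). Brunet--Derrida behavior of branching-selection particle systems on the line. \emph{Comm. Math. Phys.} 298.

Berestycki, J. and Tough, O. (2024). Selection principle for the $N$-BBM. arXiv:2407.05792.

Biggins, J. D. (1976). The first- and last-birth problems for a multitype age-dependent branching process. \emph{Adv. Appl. Probab.} 8.

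Biggins, J. D. (1977). Martingale convergence in the branching random walk. \emph{J. Appl. Probab.} 14.

Biggins, J. D. (1992). Uniform convergence of martingales in the branching random walk. \emph{Ann. Probab.} 20.

Bouchaud, J.-P. and M\'ezard, M. (2000). Wealth condensation in a simple model of economy. \emph{Physica A} 282.

Brunet, \'E. and Derrida, B. (1997). Shift in the velocity of a front due to a cutoff. \emph{Phys. Rev. E} 56.

Buraczewski, D., Kolesko, K., and Meiners, M. (2021). Self-similar solutions to kinetic-type evolution equations: beyond the boundary case. \emph{Electron. J. Probab.} 26.

Carmona, P. and Hu, Y. (2002). On the partition function of a directed polymer in a Gaussian random environment. \emph{Probab. Theory Related Fields} 124.

Comets, F., Moreno, G., and Ram\'irez, A. F. (2019). Random polymers on the complete graph. \emph{Bernoulli} 25.

Cook, J. and Derrida, B. (1990). Lyapunov exponents of large, sparse random matrices and the problem of directed polymers with complex random weights. \emph{J. Stat. Phys.} 61.

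Cordier, S., Pareschi, L., and Toscani, G. (2005). On a kinetic model for a simple market economy. \emph{J. Stat. Phys.} 120.

Cortez, R. (2018). Particle system approach to wealth redistribution. Preprint.

Deny, J. (1960). Sur l'\'equation de convolution $\mu=\mu*\sigma$. \emph{S\'eminaire Brelot--Choquet--Deny, Th\'eorie du potentiel} 4.

Derrida, B. and Spohn, H. (1988). Polymers on disordered trees, spin glasses, and traveling waves. \emph{J. Stat. Phys.} 51.

Duffie, D. and Manso, G. (2007). Information percolation in large markets. \emph{Amer. Econ. Rev. Papers and Proceedings} 97.

Durrett, R. and Liggett, T. M. (1983). Fixed points of the smoothing transformation. \emph{Z. Wahrsch. Verw. Gebiete} 64.

Durrett, R. and Remenik, D. (2011). Brunet--Derrida particle systems, free boundary problems and Wiener--Hopf equations. \emph{Ann. Probab.} 39.

Hennion, H. (1997). Limit theorems for products of positive random matrices. \emph{Ann. Probab.} 25.

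Jonckheere, M. and Shneer, S. (2026). A distributional equation approach to front propagation. arXiv:2604.16956.

Matthes, D. and Toscani, G. (2008). On steady distributions of kinetic models of conservative economies. \emph{J. Stat. Phys.} 130.

Remenik, D. (2009). Limit theorems for individual-based models in economics and finance. \emph{Stochastic Process. Appl.} 119.

Tough, O. (2023). Selection principle for the Fleming--Viot process with drift $-1$. arXiv:2306.03585.
}

\end{document}
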